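\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ww}{\mathfrak w}
\newcommand{\veff}{v_{\mathrm{eff}}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\trace}{tr}

\begin{document}

\title{Mixing for the cubic NLS in 1-d}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
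We study the defocusing cubic Nonlinear Schr\"odinger equation on the real line in thermal equilibrium. At every temperature and chemical potential we prove that it defines a Kolmogorov flow for the Gibbs measure, and that space-time translations are mixing of all orders. Thus, despite complete integrability, every measurable conserved quantity is almost surely constant. We also show that each eigenfunction of the Lax operator travels with an explicit effective velocity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the long time behavior of the defocusing cubic Nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+u_{xx}-2|u|^2u=0, \qquad (t,x)\in\R\times\R .
\end{equation}
Its symmetries include translations and the Galilean transformations
\[
u(t,x)\to e^{i\xi x-i\xi^2t}u(t,x-2\xi t).
\]
It is a completely integrable Hamiltonian system, whose list of conserved quantities begins with
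\[
H_0=\int |u|^2dx,\qquad H_1=\im\int u\bar u_x\,dx,\qquad H_2=\int |u_x|^2+|u|^4dx .
\]
Koch and Tataru \cite{KT} completed this list to a continuous family of energies $E_s$, $s>-\frac12$, which control the $H^s$ norms for all time.

How much of its initial state do these conservation laws force a solution to remember? On the circle it remembers everything, as the flow is almost periodic \cite{GK}. On the line a decaying solution disperses, and its asymptotic amplitude is given by the conserved transmission coefficient \cite{DZ,Chen}. The setting of statistical mechanics is a third one, namely solutions on the line with positive mass density. Here the conserved quantities are infinite, but they define invariant probability measures. The basic ones are the Gibbs measures
\begin{equation}\label{gibbs}
\PP=Z^{-1}\exp\big(-\beta(H_2+\mu H_0)\big)\,du,\qquad \beta>0,\quad \mu\in\R,
\end{equation}
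on the space $X=C(\R;\C)$. Their precise definition is recalled in Section~\ref{s:outline}. For $\PP$-almost every initial datum there is a unique global solution in a natural class, and the resulting flow $\Phi_t$ preserves $\PP$. This goes back to Bourgain \cite{B2}, and the version we need is proved in Appendix~\ref{a:flow}. Together with the translations, the flow gives a measure preserving action of $\R^2$,
\[
T_{\zeta}u=(\Phi_tu)(\cdot+x),\qquad \zeta=(t,x).
\]

We prove that this system forgets its initial state in a very strong sense. Recall that an invertible measure preserving map $T$ is a \emph{Kolmogorov automorphism} if for each finite measurable partition $\xi$ the tail $\sigma$-algebra $\bigcap_n\sigma(T^{-m}\xi:m\ge n)$ is trivial. Our main result can be stated without reference to the Lax operator. The underlying description of the dynamics is given in Theorem~\ref{t:gas} in the next section.

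\begin{theorem}\label{t:main}
For all $\beta>0$ and $\mu\in\R$ the following properties hold:
\begin{enumerate}
\item For each $\zeta\ne0$ the map $T_\zeta$ is a Kolmogorov automorphism of $(X,\PP)$. In particular so is the NLS flow map $\Phi_t$, for each $t\neq0$.
\item The action of $\R^2$ is mixing of all orders: if $F_1,\dots,F_k\in L^\infty(\PP)$, then
\[
\E\prod_{i=1}^kF_i\circ T_{\zeta_i}\to\prod_{i=1}^k\E F_i\qquad\text{as }\ \min_{i\ne j}|\zeta_i-\zeta_j|\to\infty .
\]
\end{enumerate}
\end{theorem}

Kolmogorov automorphisms are ergodic and have Lebesgue spectrum on the functions of mean zero \cite{CFS}. Hence the theorem has the following consequences.

\begin{cor}\label{c:main}
a) Every measurable quantity which is conserved by the NLS flow is $\PP$-almost surely constant. For $F\in L^1(\PP)$ and almost every $u$,
\[
\lim_{t\to\infty}\frac1t\int_0^tF(\Phi_su)\,ds=\E F .
\]

b) If the law of the initial datum is absolutely continuous with respect to $\PP$, then the law of the solution converges to $\PP$ on every Borel set as $t\to\pm\infty$.

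c) For $F\in L^2(\PP)$ of mean zero, the correlation $t\to\E[\bar F\cdot F\circ\Phi_t]$ is the Fourier transform of an integrable function.
\end{cor}

Part a) does not contradict integrability. The Lax operator has a dense set of eigenvalues, and each of them is conserved. However, the eigenfunctions travel to infinity, and no eigenvalue can be singled out in a measurable and time independent way. We will see that this motion is the very cause of mixing. Our proof gives no rate of mixing, and it does not extend to nonintegrable nonlinearities.

The Gibbs measures for NLS were introduced by Lebowitz, Rose and Speer \cite{LRS}. Bourgain proved their invariance on the circle \cite{B1} and passed to infinite volume in \cite{B2}; see also Bringmann and Staffilani \cite{BS}. The low regularity conservation laws of \cite{KT} and of Killip, Visan and Zhang \cite{KVZ} have since been followed by sharp well-posedness for NLS \cite{HKV}, by the invariance of white noise for KdV on the line \cite{KMV}, and by global solutions of \eqref{nls} for classes of nondecaying data \cite{Klaus,KWXZ}. These works construct flows and invariant measures. To our knowledge even the ergodicity of \eqref{nls} with respect to \eqref{gibbs} was not known.

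Ergodic properties have been established for only a few infinite Hamiltonian systems. The classical examples are the ideal gas \cite{VS}, hard rods \cite{Sinai,AGL} and harmonic crystals \cite{LL}. For nonlinear wave equations on the line, ergodicity was conjectured by McKean and Vaninsky, and McKean \cite{McKean} proved it for the sinh-Gordon equation. It is also known for the box-ball system and some of its discrete time relatives \cite{CKST,CS}. Effective velocities are a central prediction of generalized hydrodynamics \cite{Spohn}; for the Toda lattice they were derived rigorously by Aggarwal \cite{Agg}.

The paper is organized as follows. Section~\ref{s:outline} introduces the B\"acklund maps, states our second theorem, and outlines the proofs together with the earlier ideas on which they draw. Sections~\ref{s:burke}--\ref{s:add} study these maps at a fixed time, and Section~\ref{s:time} follows them along the flow. The main theorems are proved in Section~\ref{s:proof}. The appendix, which is independent of the B\"acklund maps, contains the construction of the flow.

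\section{An outline of the argument}\label{s:outline}

\subsection{The Gibbs measure}
We identify $\C$ with $\R^2$, and write $z\cdot z'=\real(z\bar z')$ and $dz$ for the area measure. Set
\[
V(z)=|z|^4+\mu|z|^2,\qquad H=-\frac1{4\beta}\Delta+\beta V\quad\text{on }L^2(\C).
\]
The operator $H$ has compact resolvent, and its lowest eigenvalue $e_0$ is simple. The normalized ground state $\Omega$ is smooth and positive, and decays faster than any Gaussian.

By Brownian motion we always mean the one with generator $\frac1{4\beta}\Delta$. For $I=[a,b]$ let $\ww_I$ be the $\sigma$-finite measure on $C(I)$ given by Brownian motion with a Lebesgue distributed starting point, and let
\[
\mm_I(du)=\exp\Big(\int_I\big(e_0-\beta V(u)\big)dx\Big)\ww_I(du).
\]
The Gibbs measure $\PP$ is the probability measure on $X$ whose marginal on each $C(I)$ is
\begin{equation}\label{marginal}
\Omega(u(a))\,\Omega(u(b))\,\mm_I(du).
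\end{equation}
Equivalently, it is the law of the stationary reversible diffusion
\begin{equation}\label{sde}
du=\gamma(u)\,dx+dB,\qquad \gamma=\frac1{2\beta}\nabla\log\Omega .
\end{equation}
This diffusion has positive transition densities and a spectral gap. Therefore $\Omega^2dz$ is its only stationary distribution, its tail $\sigma$-algebras are trivial, and the spatial translations are ergodic.

\subsection{The Lax operator and the B\"acklund maps}
The Lax operator for \eqref{nls} is
\[
\LL(u)=i\begin{pmatrix}\partial_x&-u\\ \bar u&-\partial_x\end{pmatrix}.
\]
It preserves the vectors of the form $(w,\bar w)$. Thus we may regard it as the operator $w\to iw'-iu\bar w$ on the real Hilbert space $L^2(\R;\C)$, with $\langle f,g\rangle=\real\int f\bar g\,dx$. It is essentially self-adjoint on $C_c^\infty$ for every $u\in X$, see \cite{Weidmann}. For real $\lambda$ the eigenvalue equation reads
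\begin{equation}\label{lax}
w'=-i\lambda w+u\bar w .
\end{equation}
The Wronskian $\im(w_1\bar w_2)$ of two solutions is constant. Hence, up to a real factor, at most one solution is square integrable near $-\infty$. In particular all eigenvalues are simple.

\begin{definition}\label{d:maps}
We say that $u\in X$ is \emph{$\lambda$-regular} if \eqref{lax} has a solution $w$ which is square integrable near $-\infty$ but not near $+\infty$. In that case we set
\[
Q(x)=\int_{-\infty}^x|w|^2dy,\qquad p=p_\lambda[u]=\frac{w^2}Q,\qquad U=\frac Q{c+Q}\quad(c>0),
\]
with $w$ normalized by $Q(0)=1$. The \emph{B\"acklund map} $D_\lambda$ and the \emph{addition map} $A_{\lambda,c}$ are
\[
\tilde u=D_\lambda u=u-p,\qquad u^+=A_{\lambda,c}u=u-Up .
\]
\end{definition}

These objects are Borel in $(\lambda,c,u)$, since the direction of $w(0)$ is the limit of the minimizing directions of the quadratic forms $w(0)\to\int_{-n}^0|w|^2dx$. The map $D_\lambda$ commutes with translations, and $p(x)$ depends only on the restriction of $u$ to $(-\infty,x]$.

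By differentiation, each of the functions $q=w^2/(c+Q)$, $c\ge0$, solves
\begin{equation}\label{back}
q'=|q|(2u-q)-2i\lambda q .
\end{equation}
This applies to both $p$ and $Up$. Further, $w^+=\sqrt c\,w/(c+Q)$ solves \eqref{lax} with the potential $u^+$, and
\begin{equation}\label{Uprime}
|w^+|^2=U'=|p|\,U(1-U),\qquad (\log Q)'=|p| .
\end{equation}
As $U$ increases from $0$ to $1$, the function $w^+$ is a normalized eigenfunction of $\LL(u^+)$ with eigenvalue $\lambda$. The identity
\begin{equation}\label{convex}
u^+=(1-U)\,u+U\,D_\lambda u
\end{equation}
shows that $u^+$ looks like $u$ to the left of this eigenfunction, and like $D_\lambda u$ to the right of it.

\subsection{The eigenvalues and their motion}
For $z,\tilde z\in\C$ with $z-\tilde z=re^{i\theta}$, $r>0$, we define
\begin{equation}\label{K}
K_\lambda(z,\tilde z)=\int_0^r\Big(2\,\big|\tilde z+(s-i\lambda)e^{i\theta}\big|^2+2\lambda^2+\mu\Big)ds .
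\end{equation}
The dynamics is described in terms of the two functions
\[
\Lambda(\lambda)=\iint\Omega(z)\Omega(\tilde z)\frac{e^{-\beta K_\lambda(z,\tilde z)}}{|z-\tilde z|}\,dz\,d\tilde z,\qquad
\Lambda_1(\lambda)=\iint\Omega(z)\Omega(\tilde z)\,e^{-\beta K_\lambda(z,\tilde z)}\,dz\,d\tilde z .
\]
We will see that for each $\lambda$ almost every $u$ is $\lambda$-regular. Thus $u^+$ is defined almost everywhere for the measure
\[
\M=\frac{2\,d\lambda}{\Lambda(\lambda)}\ \frac{dc}c\ \PP(du)\qquad\text{on }\ \R\times(0,\infty)\times X .
\]

\begin{theorem}\label{t:gas}
For all $\beta>0$ and $\mu\in\R$ the following properties hold:
\begin{enumerate}
\item Almost surely $\LL(u)$ has pure point spectrum.
\item For every Borel function $F\ge0$ on $X\times\R$,
\begin{equation}\label{mecke}
\E\sum_{\lambda\text{ eigenvalue of }\LL(u)}F(u,\lambda)=\int F(A_{\lambda,c}u,\lambda)\,d\M .
\end{equation}
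\item Almost surely each eigenvalue $\lambda$ of $\LL(u)$ is an eigenvalue of $\LL(\Phi_tu)$ for all $t$. The normalized eigenfunctions $w_\lambda(t)$ satisfy, for every $\varepsilon>0$,
\[
\lim_{t\to\pm\infty}\int_{|x-\veff(\lambda)t|\le\varepsilon|t|}|w_\lambda(t,x)|^2dx=1,\qquad
\veff(\lambda)=\frac{\Lambda'(\lambda)}{2\beta\Lambda_1(\lambda)} .
\]
\end{enumerate}
\end{theorem}

Formula \eqref{mecke} is the counterpart of the Mecke formula for a Poisson gas: a typical configuration with one marked particle is a typical configuration with one particle added. It shows that the density of states is $2\Lambda_1/\Lambda^2$. As $|\lambda|\to\infty$ one finds $2\Lambda_1/\Lambda^2\to1/\pi$ and $\veff\sim-4\lambda$, which are the values for the linear problem. Part (1) is to be expected from \cite{GMP,Kotani}, and is a byproduct of the proof of part (2).

\subsection{The steps of the proof}\ \medskip

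I. In Section~\ref{s:burke} we show that $D_\lambda$ preserves $\PP$, and we compute the joint law of $u$ and $D_\lambda u$. The energy densities of two functions related by \eqref{back} differ by the derivative of $K_\lambda$, and the It\^o correction to this identity cancels a Jacobian. The outcome resembles the Burke type theorems for Brownian motion in \cite{MY,OY}. The kernel in $\Lambda$ plays the role of a Baxter operator, as in \cite{PG,KS}.
\medskip

II. In Section~\ref{s:erg} a martingale argument shows that $D_\lambda$ is ergodic. For discrete systems, the link between the Burke property and ergodicity appears in \cite{CKST,CS}.
\medskip

III. In Section~\ref{s:add} we prove \eqref{mecke}. In particular $u^+$ is again typical for $\PP$, provided that $\lambda$ is chosen at random. The addition map is the classical double commutation, see \cite{Teschl}, and is a relative of the soliton addition map in \cite{KT2}. The averaging in $\lambda$ follows the idea of Kotani \cite{Kotani}.
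\medskip

IV. In Section~\ref{s:time} we show that \eqref{convex} persists along the flow, and that the transition from $u$ to $D_\lambda u$ moves with velocity $\veff(\lambda)$.
\medskip

V. Section~\ref{s:proof} concludes with a version of Hopf's argument, in the spirit of \cite{Babillot}. Once the added eigenfunction has moved far to the right, an observer at the origin cannot tell $u^+$ from $u$. Hence a function $F$ of the remote future satisfies $F(u^+)=F(u)$. But if the eigenfunction starts far to the left, then at time zero $u^+$ looks like $D_\lambda u$. It follows that $F$ is invariant under $D_\lambda$, so it is constant by step II.

\section{The B\"acklund map and the Gibbs measure}\label{s:burke}

In this section $\lambda$ is fixed and $K=K_\lambda$. In the variables $q=z-\tilde z=re^{i\theta}$ and $S=z+\tilde z$, evaluating \eqref{K} gives
\begin{equation}\label{K2}
K=\frac r2|S|^2-2\lambda\,(iq)\cdot S+(4\lambda^2+\mu)r+\frac{r^3}6\ \ge\ (2\lambda^2+\mu)r+\frac{r^3}6 .
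\end{equation}
Since $dq/|q|=dr\,d\theta$, the integrals defining $\Lambda$ and $\Lambda_1$ converge. We need two further properties of $K$.

\begin{lemma}\label{l:K}
a) If $z'$ is an interior point of the segment from $\tilde z$ to $z$, then $K(z,\tilde z)=K(z,z')+K(z',\tilde z)$.

b) With $Y=rS-2i\lambda q$ we have
\[
\nabla_SK=Y,\qquad\Delta_SK=2r,\qquad Y\cdot\nabla_qK=V(z)-V(\tilde z).
\]
\end{lemma}

\begin{proof}
Part a) is clear from \eqref{K}, and the first two identities in b) are clear from \eqref{K2}. For the third we compute
\[
\nabla_qK=\Big(\frac{|S|^2+r^2}2+4\lambda^2+\mu\Big)e^{i\theta}+2i\lambda S,\qquad
Y\cdot e^{i\theta}=q\cdot S,\qquad Y\cdot(2i\lambda S)=-4\lambda^2\,q\cdot S .
\]
It remains to note that $q\cdot S=|z|^2-|\tilde z|^2$ and $|S|^2+r^2=2|z|^2+2|\tilde z|^2$.
\end{proof}

For $I=[a,b]$ let $\mathcal B_I$ be the set of pairs $(u,\tilde u)\in C(I)^2$ such that $q=u-\tilde u=re^{i\theta}$ is a nowhere vanishing $C^1$ solution of \eqref{back}. That equation says that $q'=Y$, or equivalently
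\begin{equation}\label{polar}
r'=2r\,u\cdot e^{i\theta}-r^2=2r\,\tilde u\cdot e^{i\theta}+r^2,\qquad
\theta'=2\,\tilde u\cdot ie^{i\theta}-2\lambda .
\end{equation}
Given $u$, it can be solved globally to the right. Given $\tilde u$, it can be solved globally to the left. In both cases $r$ stays positive. Thus $(u,r(a),\theta(a))$ and $(\tilde u,r(b),\theta(b))$ are two global systems of coordinates on $\mathcal B_I$. They are related by the following identity, on which the rest of the paper is based.

\begin{proposition}\label{p:change}
As measures on $\mathcal B_I$ we have
\begin{equation}\label{change}
e^{-\beta K(u(a),\tilde u(a))}\,\mm_I(du)\,dr(a)\,d\theta(a)=e^{-\beta K(u(b),\tilde u(b))}\,\mm_I(d\tilde u)\,dr(b)\,d\theta(b).
\end{equation}
\end{proposition}

\begin{proof}
Fix $u(a)$ and $q(a)$, and let $u$ be a Brownian motion. The map $u\to\tilde u=u-q$ subtracts the adapted drift $Y$. It is a bijection onto the set of those paths $\tilde u$, starting at $u(a)-q(a)$, for which \eqref{polar} does not blow up in $I$, and its inverse is adapted. We apply Girsanov's theorem up to the first point where $|u|+|q|$ reaches $n$, let $n\to\infty$, and integrate in $u(a)$ and $q(a)$. This gives, on $\mathcal B_I$,
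\[
\ww_I(d\tilde u)\,dr(a)\,d\theta(a)=e^{G}\,\ww_I(du)\,dr(a)\,d\theta(a),\qquad
G=2\beta\int_IY\cdot du-\beta\int_I|Y|^2dx .
\]
Next we fix $\tilde u$. Then the vector field \eqref{polar} has divergence $2r$ in the variables $(r,\theta)$, so Liouville's formula gives
\[
dr(b)\,d\theta(b)=\exp\Big(2\int_Ir\,dx\Big)\,dr(a)\,d\theta(a).
\]
Finally, $dS=2\,du-Y\,dx$, and each component of $S$ has quadratic variation $2\,dx/\beta$. By It\^o's formula and Lemma~\ref{l:K}(b),
\[
\beta K(u,\tilde u)\Big|_a^b=G+\beta\int_I\big(V(u)-V(\tilde u)\big)dx+2\int_Ir\,dx .
\]
The last three displays combine to give \eqref{change}.
\end{proof}

We denote the measure \eqref{change} by $\mathfrak M_I$, and introduce the probability density
\[
\pi(z,\tilde z)=\Lambda^{-1}\,\Omega(z)\Omega(\tilde z)\,\frac{e^{-\beta K(z,\tilde z)}}{|z-\tilde z|}.
\]

\begin{proposition}\label{p:burke}
Almost every $u$ is $\lambda$-regular, and $D_\lambda$ preserves $\PP$. With $\tilde u=D_\lambda u$ we have:
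\begin{enumerate}
\item The law of $(u,\tilde u)$ on $I=[a,b]$ is $\Pi_I=\Lambda^{-1}\Omega(\tilde u(a))\,\Omega(u(b))\,\mathfrak M_I$.
\item The pair $(u(x),\tilde u(x))$ has density $\pi$, and both marginals of $\pi$ are equal to $\Omega^2$.
\item Given the restriction of $\tilde u$ to $(-\infty,x]$, the variable $u(x)$ has the positive conditional density $\pi(\cdot,\tilde u(x))/\Omega(\tilde u(x))^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe the measure $\Pi_I$ in two ways, using \eqref{marginal}. By the left side of \eqref{change}, the pair $(u(a),\tilde u(a))$ has density $\pi$, then $u$ runs to the right as the diffusion \eqref{sde}, and $q$ solves \eqref{back}. By the right side, the pair $(u(b),\tilde u(b))$ has density $\pi$, and then $\tilde u$ runs to the left as the diffusion \eqref{sde}.

It follows that $\pi$ is stationary for the Markov process $(u,u-q)$ defined by \eqref{sde} and \eqref{back}. It also follows that both marginals of $\pi$ are stationary for \eqref{sde}, so they are equal to $\Omega^2$. Thus there is a stationary process $(u,\tilde u)$ on $\R$ with marginals $\Pi_I$, and both of its components have law $\PP$. Property (3) for this process is read off from the second description, with $b=x$ and $a\to-\infty$.

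It remains to identify $q=u-\tilde u$ with $p_\lambda[u]$. Since $|q|$ is positive and stationary, its integral over each half-line is almost surely infinite. Set $Q(x)=\exp\int_0^x|q|\,dy$, and let $w$ be a continuous square root of $qQ$. Then $Q'=|w|^2$, and by \eqref{back} we have $(w^2)'=-2i\lambda w^2+2u|w|^2$. Hence $w$ solves \eqref{lax}. As $Q(-\infty)=0$ and $Q(\infty)=\infty$, the function $u$ is $\lambda$-regular and $q=w^2/Q=p_\lambda[u]$.
\end{proof}

\section{Ergodicity of the B\"acklund map}\label{s:erg}

\begin{proposition}\label{p:erg}
Let $\lambda\in\R$, and let $F$ be a bounded real function with $F\circ D_\lambda=F$ almost surely. Then $F$ is almost surely constant.
\end{proposition}

\begin{proof}
Write $D=D_\lambda$ and $\tilde u=Du$. Let $\F_x$ and $\tilde\F_x$ be the completed $\sigma$-algebras generated by $u$, respectively $\tilde u$, on $(-\infty,x]$. Then $\tilde\F_x\subset\F_x$. Set $M_x=\E[F|\F_x]$. Since $D$ preserves $\PP$,
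\[
M_x\circ D=\E[F\circ D|\tilde\F_x]=\E[M_x|\tilde\F_x].
\]
The left side has the same $L^2$ norm as $M_x$, and the right side is an orthogonal projection of $M_x$. Therefore $M_x\circ D=M_x$.

Fix $a\in\R$. The equation \eqref{sde} has a smooth drift and does not explode, so for $x\ge a$ the $\sigma$-algebra $\F_x$ is generated by $\F_a$ and the increments of $B$ on $[a,x]$. By martingale representation, $M_x-M_a=\int_a^xh\cdot dB$ with a predictable square integrable $h$. Composing with $D$ we obtain
\[
M_x-M_a=\int_a^x\tilde h\cdot d\tilde B,\qquad \tilde h=h\circ D,\quad\tilde B=B\circ D,
\]
where $\tilde h$ is predictable for the filtration $\tilde\F_x$. By \eqref{sde} and \eqref{back},
\[
d\tilde B=dB+\delta(u,\tilde u)\,dx,\qquad
\delta(z,\tilde z)=\gamma(z)-\gamma(\tilde z)-|z-\tilde z|(z+\tilde z)+2i\lambda(z-\tilde z).
\]
Thus $\tilde B$ is a semimartingale with continuous drift in the larger filtration $\F_x$, and the stochastic integral is the same in both filtrations. Since $M$ is an $\F_x$ martingale, its drift must vanish. That is, for almost every $x>a$ we have $\tilde h_x\cdot\delta(u(x),\tilde u(x))=0$ almost surely.

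Both $\tilde h_x$ and $\tilde u(x)$ are $\tilde\F_x$ measurable. By Proposition~\ref{p:burke}(3) and the continuity of $\delta$, we conclude that almost surely
\[
\tilde h_x\cdot\delta(z,\tilde u(x))=0\qquad\text{for all }z\in\C .
\]
But for any unit vector $e$ and any $\tilde z$ we have $e\cdot\delta(Re,\tilde z)=e\cdot\gamma(Re)-R^2+O(R)$ as $R\to\infty$. Also $e\cdot\gamma(Re)\le0$ for arbitrarily large $R$, because $\Omega$ decays. Hence $\tilde h=0$, and so $h=0$.

This shows that $F=M_a$ for every $a$. Thus $F$ is measurable with respect to the tail at $-\infty$, which is trivial.
\end{proof}

\section{Adding an eigenvalue}\label{s:add}

Here we prove parts (1) and (2) of Theorem~\ref{t:gas}. For fixed $x$ the map $c\to U(x)$ is a bijection from $(0,\infty)$ onto $(0,1)$. By \eqref{Uprime} it transforms the measures as follows:
\begin{equation}\label{dc}
|w^+(x)|^2\,\frac{dc}c=|p(x)|\,dU(x).
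\end{equation}
Proposition~\ref{p:burke}(2) gives $\E|p(x)|=\Lambda_1/\Lambda$. Hence for $g\in C_c^\infty(\R;\C)$ the measure $\langle w^+,g\rangle^2\,\M$ is finite when $\lambda$ is restricted to a compact set. Our aim is to compare it with the spectral measure $\sigma_{u,g}$ of $\LL(u)$ in the vector $g$.

We start on an interval $I=[a,b]$ which contains the support of $g$. Let $\sigma^{I,\theta_\pm}_{u,g}$ be the spectral measure in the vector $g$ of the Lax operator on $I$, with the self-adjoint boundary conditions
\[
w(a)\in e^{i\theta_-/2}\,\R,\qquad w(b)\in e^{i\theta_+/2}\,\R .
\]
We also define
\[
\begin{split}
\rho^-_\lambda(\theta,z)&=\frac1{\Lambda\,\Omega(z)}\int_0^\infty\Omega(z-re^{i\theta})\,e^{-\beta K_\lambda(z,\,z-re^{i\theta})}dr,\\
\rho^+_\lambda(\theta,z)&=\frac1{\Lambda\,\Omega(z)}\int_0^\infty\Omega(z+re^{i\theta})\,e^{-\beta K_\lambda(z+re^{i\theta},\,z)}dr .
\end{split}
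\]
These are continuous in $(\lambda,\theta,z)$ by \eqref{K2}. They are probability densities in $\theta\in[0,2\pi)$ by Proposition~\ref{p:burke}(2).

\begin{lemma}\label{l:finite}
If $F\ge0$ is a Borel function of $\lambda$ and of the restriction of $u$ to $I$, then
\[
\int F(u^+,\lambda)\langle w^+,g\rangle^2d\M
=\E\int_0^{2\pi}\!\!\int_0^{2\pi}\!\!\int_\R F(u,\lambda)\,\rho^-_\lambda(\theta_-,u(a))\,\rho^+_\lambda(\theta_+,u(b))\,\sigma^{I,\theta_\pm}_{u,g}(d\lambda)\,d\theta_-d\theta_+ .
\]
\end{lemma}

\begin{proof}
First fix $\lambda$, and write $p(a)=re^{i\theta}$. By Proposition~\ref{p:burke}(1), the law of $(u|_I,r,\theta)$ is
\[
\Lambda^{-1}\Omega(\tilde u(a))\,\Omega(u(b))\,e^{-\beta K(u(a),\tilde u(a))}\,\mm_I(du)\,dr\,d\theta .
\]
The point $u^+(a)$ divides the segment from $u(a)$ to $\tilde u(a)$ into two pieces of lengths $r_1=U(a)r$ and $r_2=(1-U(a))r$. We use these as variables in place of $(r,c)$. By \eqref{dc},
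\[
dr\,\frac{dc}c=\frac{r\,dr\,dU(a)}{|w^+(a)|^2}=\frac{dr_1\,dr_2}{|w^+(a)|^2}.
\]
Using also Lemma~\ref{l:K}(a), the measure $\langle w^+,g\rangle^2\frac{dc}c\,\PP(du)$ becomes
\begin{equation}\label{bracket}
\frac{\Omega(\tilde u(a))\,\Omega(u(b))}\Lambda\,e^{-\beta K(u^+(a),\tilde u(a))}\,dr_2\;
\frac{\langle w^+,g\rangle^2}{|w^+(a)|^2}\,
\Big[e^{-\beta K(u(a),u^+(a))}\,\mm_I(du)\,dr_1\,d\theta\Big].
\end{equation}

The difference $q=u-u^+=Up$ solves \eqref{back} with $q(a)=r_1e^{i\theta}$. Hence the bracket is the measure $\mathfrak M_I$ for the pair $(u,u^+)$. Writing $q(b)=r_3e^{i\theta_+}$, Proposition~\ref{p:change} shows that it equals
\[
e^{-\beta K(u(b),u^+(b))}\,\mm_I(du^+)\,dr_3\,d\theta_+ .
\]
Now $(w^+)^2$ is a positive multiple of $q$. Thus $w^+$ is a real multiple of the solution $\phi$ of \eqref{lax} with potential $u^+$ and $\phi(b)=e^{i\theta_+/2}$. Consequently $\theta=2\arg\phi(a)$ and the quotient $\langle w^+,g\rangle^2/|w^+(a)|^2$ depend only on $(u^+,\lambda,\theta_+)$. Since
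\[
\tilde u(a)=u^+(a)-r_2e^{i\theta},\qquad u(b)=u^+(b)+r_3e^{i\theta_+},
\]
the integrals in $r_2$ and $r_3$ are those which define $\rho^\mp_\lambda$. By \eqref{marginal}, what remains of \eqref{bracket} is
\[
\Lambda\,\rho_\lambda^-(\theta,u^+(a))\,\rho_\lambda^+(\theta_+,u^+(b))\,\frac{\langle\phi,g\rangle^2}{|\phi(a)|^2}\,d\theta_+\,\PP(du^+).
\]

Next we integrate against $2\,d\lambda/\Lambda$, with $u^+$ and $\theta_+$ fixed. Differentiating \eqref{lax} in $\lambda$ gives $\big(\im(\bar\phi\,\partial_\lambda\phi)\big)'=-|\phi|^2$, so that
\[
\partial_\lambda\theta=\frac{2\|\phi\|_{L^2(I)}^2}{|\phi(a)|^2},\qquad
\frac{2\langle\phi,g\rangle^2}{|\phi(a)|^2}\,d\lambda=\frac{\langle\phi,g\rangle^2}{\|\phi\|^2_{L^2(I)}}\,d\theta .
\]
The values of $\lambda$ with $\theta=\theta_-$ modulo $2\pi$ are exactly the eigenvalues for the boundary conditions $\theta_\pm$, and the last quotient is their mass in $\sigma^{I,\theta_\pm}_{u^+,g}$. The lemma follows by changing variables from $\lambda$ to $\theta$.
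\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gas}(1),(2)]
We claim that for all Borel $F\ge0$,
\begin{equation}\label{meckeg}
\E\int F(u,\lambda)\,\sigma_{u,g}(d\lambda)=\int F(u^+,\lambda)\,\langle w^+,g\rangle^2d\M .
\end{equation}
It suffices to take $F=G(u)f(\lambda)$, where $f\in C_c(\R)$ and $G$ is bounded and depends on $u$ in a compact interval. Let $\chi_{L,k}(u)$ be the indicator of the event $|u(-L)|,|u(L)|\le k$. We apply Lemma~\ref{l:finite} to $F\chi_{L,k}$ on $I=[-L,L]$.

Since $C_c^\infty$ is a core for $\LL(u)$, the operators on $I$ converge to $\LL(u)$ in the strong resolvent sense as $L\to\infty$, for any choice of boundary conditions. So for each $u$ the measures $\sigma^{I,\theta_\pm}_{u,g}$, which have mass $\|g\|_{L^2}^2$, converge weakly to $\sigma_{u,g}$, uniformly in $\theta_\pm$. The test functions
\[
\lambda\to f(\lambda)\,\rho_\lambda^-(\theta_-,z_-)\,\rho_\lambda^+(\theta_+,z_+),\qquad |z_\pm|\le k,
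\]
form a compact subset of $C_0(\R)$, so the convergence is uniform over them as well. As $\rho^\pm_\lambda$ are probability densities, dominated convergence shows that for fixed $k$
\[
\int(F\chi_{L,k})(u^+,\lambda)\,\langle w^+,g\rangle^2d\M-\E\int(F\chi_{L,k})(u,\lambda)\,\sigma_{u,g}(d\lambda)\to0\qquad\text{as }L\to\infty .
\]
Removing the cutoff produces errors which tend to zero as $k\to\infty$, uniformly in $L$. For the second term this holds by stationarity. For the first we use that $|u^+|\le|u|+|p|$, that the right side is stationary under $d\lambda\,\PP(du)$, and that on the support of $f$ the $(\lambda,u)$ marginal of $\langle w^+,g\rangle^2\M$ has an integrable density with respect to $d\lambda\,\PP(du)$. This proves \eqref{meckeg}.

On the right of \eqref{meckeg}, $\lambda$ is always an eigenvalue of $\LL(u^+)$. Hence almost surely $\sigma_{u,g}$ is carried by the eigenvalues of $\LL(u)$. Letting $g$ run through a sequence $g_n$ which is dense in $L^2$, we get part (1). Now $\sigma_{u,g}$ gives the mass $\langle w_{u,\lambda},g\rangle^2$ to an eigenvalue $\lambda$ with normalized eigenfunction $w_{u,\lambda}$. We apply \eqref{meckeg} with $g=g_n$ to the function $F/\langle w_{u,\lambda},g_n\rangle^2$, restricted to the set of pairs $(u,\lambda)$ for which $n$ is the first index with $\langle w_{u,\lambda},g_n\rangle\ne0$. Summing in $n$ gives \eqref{mecke}.
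\end{proof}

\section{The time evolution of the B\"acklund maps}\label{s:time}

We now let $u$ evolve. The solution class $\UU$ is defined in Appendix~\ref{a:flow}. Its elements are not differentiable, so some care is needed with the time part of the Lax pair.

\begin{lemma}\label{l:time}
Let $u\in\UU$, and suppose that $u(0)$ is $\lambda$-regular. Then $u(t)$ is $\lambda$-regular for all $t$, and $p(t,x)=p_\lambda[u(t)](x)$ is continuous. There is a positive $C^1$ function $Q$ on $\R^2$ with $Q(0,0)=1$ and
\begin{equation}\label{Qtx}
\partial_x\log Q=|p|,\qquad\partial_t\log Q=j:=4\lambda|p|-2\im(u\bar p).
\end{equation}
For each $c\ge0$ the function $u-\dfrac Q{c+Q}\,p$ solves \eqref{nls} in the sense of distributions.
\end{lemma}

\begin{proof}
It suffices to work on $|t|\le\tau$ for arbitrary $\tau$. We may also assume that $\lambda=0$, as the general case is obtained by the Galilean transformation
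\[
(u,w,Q)\to\big(e^{-2i\lambda x-4i\lambda^2t}u,\ e^{-i\lambda x-2i\lambda^2t}w,\ Q\big)(t,x+4\lambda t).
\]
Set $P=i\partial_t+\partial_x^2$.
\smallskip

\emph{Step 1. We extend the solution $w(0)$ of Definition~\ref{d:maps} to a continuous function $w$ with}
\begin{equation}\label{pair}
w_x=u\bar w,\qquad Pw=2|u|^2w .
\end{equation}
Let $u_\epsilon$ be a mollification of $u$ in $x$. It is $C^1$ in $t$, and the error $e_\epsilon=Pu_\epsilon-2|u_\epsilon|^2u_\epsilon$ tends to zero locally uniformly. Choose a test function $\chi\ge0$ with integral one and with very small support near $0$. Then for $|t|\le\tau$ and small $\epsilon$, the real linear map $w\to\int\chi w\,dx$ is an isomorphism from the solutions of $w_x=u_\epsilon(t)\bar w$ onto $\C$, with a uniformly bounded inverse. Let $w_\epsilon(t)$ be the solution which corresponds to $\alpha(t)\in\C$, where $\alpha$ solves the real linear ODE
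\[
i\dot\alpha=\int\big(2\chi|u_\epsilon|^2-\chi''\big)w_\epsilon\,dx,\qquad\alpha(0)=\int\chi\,w(0)\,dx .
\]
The coefficients of this ODE converge uniformly as $\epsilon\to0$. Hence $w_\epsilon$ and $\partial_xw_\epsilon$ converge locally uniformly, and the limit $w$ satisfies the first equation in \eqref{pair}.

The function $E=Pw_\epsilon-2|u_\epsilon|^2w_\epsilon$ satisfies $\int\chi E\,dx=0$ by construction. Using $\partial_xw_\epsilon=u_\epsilon\bar w_\epsilon$, we find
\[
i\partial_t\bar w_\epsilon+\partial_x^2\bar w_\epsilon=-\bar E+2w_\epsilon\partial_x\bar u_\epsilon,
\qquad\text{and then}\qquad
E_x=-u_\epsilon\bar E+e_\epsilon\bar w_\epsilon .
\]
So $iE$ solves the same equation in $x$ as $w_\epsilon$, up to the source $ie_\epsilon\bar w_\epsilon$. By the choice of $\chi$ it follows that $E\to0$ locally uniformly. This gives the second equation in \eqref{pair}.
\smallskip

\emph{Step 2. The function $Q$.} Since $w$, $w_x$ and $Pw$ are continuous, mollification in $x$ justifies the identities
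\[
\partial_t|w|^2=-2\partial_x\im(\bar ww_x),\qquad P(w^2)=2wPw+2w_x^2 .
\]
By the first one there is a $C^1$ function $Q$ with
\[
Q_x=|w|^2,\qquad Q_t=-2\im(u\bar w^2),\qquad Q(0,x)=\int_{-\infty}^x|w(0,y)|^2dy .
\]
In particular $|Q_t|\le2|u|Q_x$. Let $k=2\sup\{|u(s,y)|:|s|\le\tau,\ |y|\le2|x|\}$, which is $o(|x|)$. Following $Q$ along lines of slope $\pm k$, we obtain for large $|x|$
\[
Q(0,x-k\tau)\le Q(t,x)\le Q(0,x+k\tau).
\]
Therefore $Q>0$, $Q(t,-\infty)=0$ and $Q(t,\infty)=\infty$. This shows that $u(t)$ is $\lambda$-regular with $p=w^2/Q$, and proves \eqref{Qtx}.
\smallskip

\emph{Step 3. The new solution.} The function $Q$ is $C^2$ in $x$, and we have
\[
PQ=2\bar uw^2,\qquad(w^2)_x=2u|w|^2,\qquad P(w^2)=4|u|^2w^2+2u^2\bar w^2 .
\]
For $q=w^2/(c+Q)$ the product rule now yields
\[
Pq=4|u|^2q+2u^2\bar q-4u|q|^2-2\bar uq^2+2|q|^2q=2|u|^2u-2|u-q|^2(u-q).
\]
Thus $u-q$ solves \eqref{nls}.
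\end{proof}

From now on $u(t)=\Phi_tu$, and $p$, $Q$ and $U=Q/(c+Q)$ denote the above functions of $(t,x)$.

\begin{cor}\label{c:time}
For each $\lambda$, almost every $u$, and all $c>0$ and $t\in\R$ we have
\begin{equation}\label{flowplus}
\Phi_t(A_{\lambda,c}u)=u(t)-U(t)\,p(t).
\end{equation}
This potential has the eigenvalue $\lambda$, and its normalized eigenfunction has squared modulus $\partial_xU(t,x)$.
\end{cor}

\begin{proof}
The function $\tilde u(t)=u(t)-p(t)=D_\lambda\Phi_tu$ is a continuous solution which has law $\PP$ at each time. By Proposition~\ref{p:flow}(b) it belongs to $\UU$ almost surely. The solution $u-Up=(1-U)u+U\tilde u$ then also belongs to $\UU$, since $0<U<1$ and $|U_x|\le|u|+|\tilde u|$. So \eqref{flowplus} follows from uniqueness. The right side of \eqref{flowplus} is $A_{\lambda,c'}u(t)$ with $c'=c/Q(t,0)$, and the last claim is \eqref{Uprime}.
\end{proof}

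To locate the transition in \eqref{flowplus} we need the growth rate of $Q$. It is given by the linear form
\[
\ell_\lambda(t,x)=\frac{\Lambda_1(\lambda)}{\Lambda(\lambda)}\big(x-\veff(\lambda)t\big).
\]

\begin{lemma}\label{l:lln}
a) For each $\lambda$ we have $\E|\log Q(\zeta)-\ell_\lambda(\zeta)|=o(|\zeta|)$ as $|\zeta|\to\infty$. For each $\lambda$ and $\zeta$, almost surely $s^{-1}\log Q(s\zeta)\to\ell_\lambda(\zeta)$ as $s\to\pm\infty$.

b) For each $\zeta\ne0$ the function $\lambda\to\ell_\lambda(\zeta)$ is continuous and has only isolated zeros.
\end{lemma}

\begin{proof}
a) The fields $|p|$ and $j$ in \eqref{Qtx} are stationary under the action $T_\zeta$, and are integrable by Proposition~\ref{p:burke}(2). By \eqref{K2} we have $\partial_\lambda K_\lambda(u,\tilde u)=8\lambda|p|-4\im(u\bar p)=2j$. Therefore
\[
\E|p|=\frac{\Lambda_1}\Lambda,\qquad\E j=-\frac{\Lambda'}{2\beta\Lambda},\qquad\ell_\lambda(t,x)=x\,\E|p|+t\,\E j .
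\]
Since translations are ergodic, $x^{-1}\log Q(0,x)\to\E|p|$ in $L^1$. In the time direction the ergodic theorem gives only $t^{-1}\log Q(t,0)\to\bar j$ in $L^1$ as $t\to\pm\infty$, for some random variable $\bar j$ with mean $\E j$. However, by \eqref{Qtx},
\[
\big(\log Q(t,0)\big)\circ T_{(0,x)}-\log Q(t,0)=\int_0^x\big(|p(t,y)|-|p(0,y)|\big)dy,
\]
and this is bounded in $L^1$ uniformly in $t$. So $\bar j$ is translation invariant, and hence constant. The first claim follows from the cocycle identity
\[
\log Q(t,x)=\log Q(t,0)+\big(\log Q(0,x)\big)\circ\Phi_t .
\]
The almost sure limit exists by Birkhoff's theorem for the flow $T_{s\zeta}$, and the first claim identifies it.

b) For complex $\lambda$ in a compact set, \eqref{K2} gives $\real K_\lambda\ge r^3/6-Cr$. Thus $\Lambda$ and $\Lambda_1$ are entire. On the real line they are positive, and $\Lambda(\lambda)\to0$ as $\lambda\to\pm\infty$ by \eqref{K2} and dominated convergence. Suppose that the entire function
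\[
\Lambda(\lambda)\,\ell_\lambda(t,x)=x\Lambda_1(\lambda)-\frac t{2\beta}\Lambda'(\lambda)
\]
vanishes identically, with $(t,x)\ne0$. Then $t\ne0$, and $\Lambda$ is monotone on $\R$. This is impossible for a positive function which tends to zero at both ends.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem~\ref{t:gas}}
Only part (3) remains. By \eqref{mecke} it suffices to prove it for the pairs $(A_{\lambda,c}u,\lambda)$, with $(\lambda,c,u)$ outside an $\M$-null set. By Corollary~\ref{c:time} the eigenvalue $\lambda$ persists, and the mass of the eigenfunction to the left of $x$ is $U(t,x)$. We apply Lemma~\ref{l:lln}(a) with $\zeta=(1,v)$ for all rational $v$. As $t\to+\infty$ it gives $U(t,vt)\to0$ if $v<\veff(\lambda)$, and $U(t,vt)\to1$ if $v>\veff(\lambda)$. As $t\to-\infty$ the two limits are exchanged. This proves the claim.

\subsection{Functions which do not see an added eigenvalue}
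Let $J$ be a compact interval of positive length, and let $\M_J$ be the restriction of $\M$ to $\lambda\in J$. By \eqref{mecke}, if $N\subset X$ is a $\PP$-null set then $u^+\notin N$ almost everywhere for $\M$. So the hypothesis of the next proposition does not depend on the choice of a representative for $F$.

\begin{proposition}\label{p:rigid}
Let $F\in L^\infty(\PP)$ be real, and suppose that $F(u^+)=F(u)$ almost everywhere for $\M_J$. Then $F$ is almost surely constant.
\end{proposition}

\begin{proof}
Here all functions are taken at time zero. For $y\in\R$ consider the probability measure
\[
\Q_y=Z_J^{-1}\,|w^+(y)|^2\,\M_J,\qquad Z_J=\int_J\frac{2\Lambda_1}{\Lambda^2}\,d\lambda,
\]
which describes an eigenfunction added near $y$. By \eqref{dc}, under $\Q_y$ the pair $(\lambda,u)$ has the law
\[
Z_J^{-1}|p(y)|\,\frac{2\,d\lambda}{\Lambda}\,\PP(du),\qquad\lambda\in J,
\]
and $U(y)$ is independent of it and uniform in $(0,1)$. By \eqref{mecke}, the law of $u^+$ has the density $n\circ T_{(0,y)}$ with respect to $\PP$, where
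\[
n(u)=Z_J^{-1}\sum_{\lambda\in J\text{ eigenvalue of }\LL(u)}|w_{u,\lambda}(0)|^2,\qquad\E n=1 .
\]

Let $G$ be a bounded Lipschitz function on $C([-R,R])$. We have $u^+-D_\lambda u=(1-U)p$. For $|x|\le R$ and $y<-R$, \eqref{Uprime} gives
\[
1-U(x)\le\frac{1-U(y)}{U(y)}\exp\Big(-\int_y^{-R}|p|\,dx\Big).
\]
Translation by $y$ turns $\Q_y$ into $\Q_0$, whose $(\lambda,u)$ marginal is absolutely continuous with respect to $d\lambda\,\PP(du)$. So under $\Q_0$ we have $\int_0^\infty|p|\,dx=\infty$ almost surely, and the suprema of $|p|$ over intervals of length $2R$ form a tight family. It follows that $\int|G(u^+)-G(D_\lambda u)|\,d\Q_y\to0$ as $y\to-\infty$. Using the hypothesis on $F$, we obtain as $y\to-\infty$
\[
\E\big[(n\circ T_{(0,y)})\,FG\big]=\int F(u)\,G(u^+)\,d\Q_y
=Z_J^{-1}\int_J\E\big[|p(y)|\,F\cdot G\circ D_\lambda\big]\frac{2\,d\lambda}{\Lambda}+o(1).
\]

We average this over $y\in[-L,0]$ and let $L\to\infty$. Since translations are ergodic, the averages of $n\circ T_{(0,y)}$ and of $|p(y)|$ converge in $L^1(\PP)$ to $1$, respectively to $\Lambda_1/\Lambda$. Hence
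\[
\E[FG]=\int_J\E[F\cdot G\circ D_\lambda]\,\nu(d\lambda),\qquad\nu(d\lambda)=Z_J^{-1}\frac{2\Lambda_1}{\Lambda^2}\,d\lambda .
\]
As $D_\lambda$ preserves $\PP$, both sides are continuous in $G\in L^2(\PP)$. By density we may take $G=F$. Since $\nu$ is a probability measure on $J$, this gives
\[
\int_J\|F-F\circ D_\lambda\|_{L^2(\PP)}^2\,\nu(d\lambda)=0 .
\]
So $F$ is invariant under some $D_\lambda$, and is constant by Proposition~\ref{p:erg}.
\end{proof}

\subsection{The Kolmogorov property}
We use two classical facts about automorphisms of a standard probability space, see \cite{RS} and \cite[\S\S12--13]{Rokhlin}. First, $T$ is a Kolmogorov automorphism if and only if $T^{-1}$ is one. Second, it is enough to verify the triviality of the tail for an increasing sequence of finite partitions which together generate the $\sigma$-algebra.

Let $\zeta\ne0$. By Lemma~\ref{l:lln}(b), after replacing $\zeta$ with $-\zeta$ if necessary, there is an interval $J$ on which $\ell_\lambda(\zeta)<0$. Set $T=T_\zeta$. By the second fact, it suffices to consider a partition $\xi$ generated by finitely many events of the form
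\[
\real u(y)>s\qquad\text{or}\qquad\im u(y)>s,\qquad y,s\text{ rational}.
\]
We write $\xi(u)$ for the element of $\xi$ which contains $u$.

Fix $\lambda\in J$ and one such pair $(y,s)$. The variables $\real u(y)$ and $\im u(y)$ have bounded densities, and $|p|$ is integrable. By stationarity and the Borel--Cantelli lemma, almost surely for all large $m$,
\[
|\real(T^mu)(y)-s|\ge m^{-2},\qquad|\im(T^mu)(y)-s|\ge m^{-2},\qquad|p(m\zeta+(0,y))|\le m^2 .
\]
On the other hand, by Lemma~\ref{l:lln}(a) and \eqref{Qtx}, almost surely
\[
\log Q(m\zeta+(0,y))=m\,\ell_\lambda(\zeta)+o(m).
\]
Since $U\le Q/c$, formula \eqref{flowplus} shows that $(T^mu^+)(y)-(T^mu)(y)$ decays exponentially in $m$. We conclude that, almost everywhere for $\M_J$,
\begin{equation}\label{names}
\xi(T^mu^+)=\xi(T^mu)\qquad\text{for all large }m .
\end{equation}

The indicator $F$ of a tail event agrees almost surely with a Borel function of the sequence $(\xi(T^mu))_{m\ge1}$ which is unchanged when finitely many entries are altered. By \eqref{names} it satisfies the hypothesis of Proposition~\ref{p:rigid}, so it is constant. This proves Theorem~\ref{t:main}(1).

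\subsection{Mixing of all orders}
We argue by induction on $k$, the case $k=1$ being trivial. By approximation we may assume that the $F_i$ are real bounded Lipschitz functions on $C([-R,R])$. Let $\zeta_i^n$ be points with $|\zeta_i^n-\zeta_j^n|\to\infty$ for $i\ne j$. It suffices to prove the convergence along a subsequence, so we may assume that the directions of $\zeta_i^n-\zeta_j^n$ converge to unit vectors $e_{ij}$.

By Lemma~\ref{l:lln}(b) there is an interval $J$ on which none of the functions $\ell_\lambda(e_{ij})$ vanishes. Their signs order the $k$ points, and after relabeling we have $\ell_\lambda(e_{i1})<0$ for all $i\ge2$ and $\lambda\in J$. Set
\[
\eta_i^n=\zeta_i^n-\zeta_1^n,\qquad G_n=\prod_{i=2}^kF_i\circ T_{\eta_i^n}.
\]
For $\lambda\in J$ and $i\ge2$, Lemma~\ref{l:lln}(a) shows that $Q(\eta_i^n)\to0$ in probability. By \eqref{flowplus} and \eqref{Qtx},
\[
\|T_{\eta_i^n}u^+-T_{\eta_i^n}u\|_{C([-R,R])}\le\frac{Q(\eta_i^n)}c\,W\circ T_{\eta_i^n},\qquad
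W=\exp\Big(\int_0^R|p(0,y)|\,dy\Big)\sup_{|y|\le R}|p(0,y)| .
\]
The law of $W\circ T_{\eta_i^n}$ does not depend on $n$. Hence $G_n(u^+)-G_n(u)\to0$ in measure for the probability $\Q_0$, which is equivalent to $\M_J$.

Pass to a subsequence along which $G_n$ converges weakly in $L^2(\PP)$ to some $G$. By the Banach--Saks theorem, the arithmetic means of a further subsequence converge to $G$ strongly. Under $\Q_0$ both $u$ and $u^+$ have laws which are absolutely continuous with respect to $\PP$, so these means converge in $\Q_0$ measure both at $u$ and at $u^+$. Therefore $G(u^+)=G(u)$ almost everywhere for $\M_J$, and $G$ is constant by Proposition~\ref{p:rigid}. By the induction hypothesis $G=\lim\E G_n=\prod_{i\ge2}\E F_i$. Thus
\[
\E\prod_{i=1}^kF_i\circ T_{\zeta_i^n}=\E[F_1G_n]\to\prod_{i=1}^k\E F_i .
\]
The proof of Theorem~\ref{t:main} is complete.

\appendix

\section{The flow on the support of the Gibbs measure}\label{a:flow}

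The construction follows the scheme of \cite{B2,BS}, where invariance is used to bound the growth of solutions in $x$. We give the details because we need a deterministic uniqueness statement, for all $\beta$ and $\mu$.

Let $\UU$ be the set of continuous functions $u:\R^2\to\C$ which solve \eqref{nls} in the sense of distributions, and which satisfy for each $\tau$, as $R\to\infty$,
\begin{equation}\label{class}
\sup_{|t|\le\tau,\,|x|\le R}|u(t,x)|^2=o(\log R),\qquad\sup_{|t|\le\tau}\|u(t)\|_{C^{1/5}([-R,R])}\le R^{o(1)} .
\end{equation}
This class is invariant under space-time translations and Galilean transformations.

\begin{proposition}\label{p:flow}
a) Two elements of $\UU$ which agree at $t=0$ are equal.

b) A random continuous solution of \eqref{nls} which has law $\PP$ at each time belongs to $\UU$ almost surely.

c) Such a random solution exists.
\end{proposition}

The set $\UU$ is Borel in $C(\R^2)$, and by a) the continuous map $u\to u(0)$ is injective on it. By the Lusin--Souslin theorem its image $X_0\subset X$ is Borel, and the inverse map is Borel. This defines a measurable flow $\Phi_t$ on $X_0$ which commutes with translations. By b) and c), $\PP(X_0)=1$ and $\Phi_t$ preserves $\PP$.

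\begin{proof}
a) Let $P=i\partial_t+\partial_x^2$, and let $\|\cdot\|$ denote the norm in $L^2([0,\tau]\times\R;\langle x\rangle^{-9/10}dt\,dx)$. Suppose that $f$ is compactly supported in $x$, with $f(0)=0$ and $Pf\in L^2$. We claim that
\begin{equation}\label{weighted}
\|e^{-\kappa t}f\|\le\frac C\kappa\|e^{-\kappa t}Pf\|,\qquad\kappa>0 .
\end{equation}
To see this, extend $Pf$ by zero for $t>\tau$, extend $f$ by Duhamel's formula, and take the Laplace transform in $t$. Then $P^{-1}$ becomes convolution in $x$ with $e^{ik|x|}/(2ik)$, where $\im k^2=\kappa$ and $\im k>0$. The modulus of this kernel is even and decreasing, with integral $(|k|\im k)^{-1}\le2/\kappa$. So the convolution is dominated by $2/\kappa$ times the maximal function. The latter is bounded on $L^2(\langle x\rangle^{-9/10}dx)$, since this is an $A_2$ weight \cite{Muck}. Plancherel's theorem in $t$ now gives \eqref{weighted}.

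Let $d=u_1-u_2$ be the difference of the two solutions, so that $|Pd|\le6\max_j|u_j|^2\,|d|$. Set
\[
f=\chi(x/R)\,(\varphi_\epsilon*d),\qquad\epsilon=R^{-1/2},
\]
where $\varphi_\epsilon$ is a compactly supported mollifier in $x$, and $\chi$ is a cutoff to $[-2,2]$ which equals one on $[-1,1]$. By \eqref{class}, on the support of $f$ mollification changes $d$ and $Pd$ by at most $R^{-1/10+o(1)}$. The terms where derivatives fall on the cutoff are at most $R^{-1/2+o(1)}$. Hence
\[
|Pf|\le k_R|f|+R^{-1/10+o(1)}\,1_{|x|\le2R},\qquad k_R=o(\log R).
\]
We use \eqref{weighted} with $\kappa=2Ck_R+1$ and absorb the first term. Since $\|1_{|x|\le2R}\|\lesssim R^{1/20}$, we obtain
\[
\|f\|\le e^{\kappa\tau}R^{-1/20+o(1)}=R^{-1/20+o(1)} .
\]
Letting $R\to\infty$ gives $d=0$ on $[0,\tau]$. Negative times follow by time reversal.
\smallskip

b) Subtracting the equation \eqref{sde} for the reversed process from the one for the forward process shows that $2(u(x)-u(y))$ is a difference of two Brownian increments. Thus, under $\PP$, we have $\|u(x)-u(y)\|_{L^m(\PP)}\lesssim_m|x-y|^{1/2}$ for each $m<\infty$. By \eqref{nls} it follows that, at each point $(t,x)$ and for $\epsilon\le1$,
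\[
\|u-\varphi_\epsilon*u\|_{L^m}\lesssim_m\epsilon^{1/2},\qquad\|\partial_t(\varphi_\epsilon*u)\|_{L^m}\lesssim_m\epsilon^{-3/2},
\]
with the norms taken on the probability space. Choosing $\epsilon=|t-s|^{1/2}$ we get
\begin{equation}\label{kolm}
\|u(t,x)-u(s,y)\|_{L^m}\lesssim_m\big(|t-s|+|x-y|\big)^{1/4}\qquad\text{for }|t-s|+|x-y|\le1 .
\end{equation}
By Kolmogorov's criterion, the space-time $C^{1/5}$ norms of $u$ on unit squares have uniformly bounded moments of every order. By the Borel--Cantelli lemma, the $C^{1/5}$ norm on $[-\tau,\tau]\times[-R,R]$ is almost surely at most $R^{o(1)}$.

For the first bound in \eqref{class}, it now suffices to consider dyadic $R$ and the $O(R^3)$ points of a grid of mesh $1/R$. As $\Omega$ decays faster than any Gaussian, at each of these points the event $|u|^2>\varepsilon\log R$ has probability $O_\varepsilon(R^{-4})$. Another application of the Borel--Cantelli lemma concludes the proof.
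\smallskip

c) Let $\PP_L$ be the Gibbs measure on $L$-periodic functions. By Bourgain's theorem \cite{B1} and the conservation of mass, it is invariant under the periodic NLS flow. Let $k_s$ be the kernel of $e^{-s(H-e_0)}$. On an interval $[a,b]$ of length less than $L$, the density of $\PP_L$ with respect to $\PP$ is
\[
\frac{k_{L-(b-a)}(u(b),u(a))}{\Omega(u(a))\,\Omega(u(b))\,\trace e^{-L(H-e_0)}}
\]
by the Feynman--Kac formula. Since $V$ has quartic growth, the semigroup is intrinsically ultracontractive \cite[\S6]{DS}, that is, $k_s(z,z')\le C_s\Omega(z)\Omega(z')$. Together with the spectral gap, this shows that the above density tends to $1$ uniformly as $L\to\infty$.

The proof of \eqref{kolm} uses only the law of $u(t)$ on intervals of bounded length. So it applies to the periodic solutions, uniformly in large $L$, and their laws are tight in $C(\R^2)$. Any limit point is the law of a continuous solution of \eqref{nls} which has law $\PP$ at each time.
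\end{proof}

\end{document}
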